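\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\begin{document}

\title[Bundles of rank four in dimension seven]{Vector bundles of rank four
on the punctured spectrum of a local ring of dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct, for every prime $p$, a non-free vector bundle of rank $4$ on
the punctured spectrum of any regular (or Cohen--Macaulay) local ring of
dimension $7$ and characteristic $p$. The previously published examples in
dimension $d\geq 7$ have rank at least $d-2$. Our bundle is the cohomology of
a monad whose terms involve a rank $2$ bundle in dimension $6$. This rank $2$
bundle is defined by explicit additive polynomials, and the equation of the
monad is solved by means of the Brian\c{c}on--Skoda theorem. As a by-product
we obtain, in every positive characteristic, an indecomposable rank $2$ bundle
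on ${\mathbb P}^5$ which is not semistable and has the Chern classes of a
split bundle.
\end{abstract}

\maketitle

\section*{Introduction}

Let $U$ be the punctured spectrum of a regular local ring of dimension $d$.
G. Horrocks \cite{ho1} classified the vector bundles on $U$, up to free direct
summands, by means of complexes with cohomology of finite length. His theory
has a graded version, concerning bundles on ${\mathbb P}^{d-1}$, which
I. Coand\u{a} \cite{coa} extended to coherent sheaves and expressed in terms
of modules over the exterior algebra. The classification does not tell us the
least rank occurring in a stable equivalence class. The basic question of the
subject therefore remains open, on $U$ as well as on projective space:
\textit{how small can the rank of a non-free bundle be}? We refer to
R. Hartshorne \cite{ha1}, \cite{ha2} for this question and for its relation
with complete intersections.

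Non-free bundles of rank $d-2$ exist for every $d\geq 4$, by a construction of
H. Tango \cite{ta1}. Below this rank, only a few examples are known. For $d=5$
there are the rank $2$ bundle of Horrocks and Mumford \cite{hmu} and, in
positive characteristic, the rank $2$ bundles of N. Mohan Kumar \cite{kum} and
of Kumar, C. Peterson and A.P. Rao \cite{kp1}. For $d=6$ there are the rank
$3$ bundles of Horrocks \cite{ho2} and, in characteristic $2$, the rank $2$
bundle of Tango \cite{ta2} and the bundles from \cite{kp1}. A recent account
can be found in the introduction of Ran and Rathmann \cite{rar}. To our
knowledge, the literature contains no non-free bundle of rank less than $d-2$
with $d\geq 7$, graded or not, in any characteristic. There are, on the other
hand, splitting criteria for such bundles, see Evans and Griffith \cite{egr}
and Kumar, Peterson and Rao \cite{kp2}.

The main result of this paper (Theorem 4.4) is the following.

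\vskip2mm
\textit{The punctured spectrum of every Cohen--Macaulay local ring of
dimension} $7$ \textit{and of prime characteristic carries a non-free vector
bundle of rank} $4$.
\vskip2mm

\noindent
All these bundles are pulled back from a single bundle on
${\mathbb A}^7\setminus \{0\}$ over ${\mathbb F}_p$. The result concerns the
local question. The construction is not homogeneous, and we do not obtain a
bundle on ${\mathbb P}^6$ (see Remark 4.5). It says nothing about
characteristic $0$.

In the first section we show how to gain one dimension. We start with a rank
$2$ bundle on ${\mathbb A}^d\setminus \{0\}$ generated by $2r+2$ sections, one
of whose Pl\"ucker coordinates is redundant, and we produce a bundle of rank
$2r$ on ${\mathbb A}^{d+1}\setminus \{0\}$. The monad that we use has the
shape of the instanton monad of Atiyah, Drinfeld, Hitchin and Manin, in the
form given by Donaldson \cite{don}, with the rank $2$ bundle in place of the
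auxiliary vector space. The closest earlier constructions are those of
\cite{kum} and \cite{kp1}. We take from them the idea of gaining a dimension
from a rank $2$ bundle with few generators, and the idea of using the
Frobenius morphism to pass from a hypersurface to its infinitesimal
neighbourhoods.

In the second section we construct a rank $2$ bundle with six generators on
the punctured spectrum of a singular hypersurface of dimension $6$. One row of
its Pl\"ucker matrix consists of additive polynomials in two variables.

In the third section we prove that one entry of this matrix is integral over a
high power of the ideal generated by that row.

In the fourth section we transfer the matrix to a polynomial ring in six
variables. There the Brian\c{c}on--Skoda theorem turns the integral dependence
into the redundancy needed in the first section, and the main result follows.

In the fifth section we observe that the rank $2$ bundle is homogeneous. We
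deduce that, \textit{in every positive characteristic}, ${\mathbb P}^5$
\textit{carries an indecomposable rank} $2$ \textit{bundle which is not
semistable and has the Chern classes of a split bundle} (Theorem 5.1). Over
$\mathbb C$, the statement of Grauert and Schneider \cite{grs}, which is still
a conjecture, predicts that such a bundle does not exist.

\vskip3mm
{\bf Notation.}\quad
We work over the field $k={\mathbb F}_p$, where $p$ is an arbitrary prime.

(i) We put $U_d:={\mathbb A}^d\setminus \{0\}$. A vector bundle on $U_d$ is
\textit{non-free at the origin} if its restriction to the punctured spectrum
of ${\mathcal O}_{{\mathbb A}^d,0}$ is not free.

(ii) A \textit{monad} is a complex of vector bundles
$E'\overset{\alpha}{\rightarrow}E\overset{\beta}{\rightarrow}E''$ with
$\alpha$ injective and $\beta$ surjective on every fibre. Its
\textit{cohomology} $\text{Ker}\,\beta/\text{Im}\,\alpha$ is a vector bundle,
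whose formation commutes with pull-back.

(iii) The integral closure of an ideal $\mathfrak a$ is denoted by
$\overline{\mathfrak a}$. If $\nu$ is a valuation, $\nu({\mathfrak a})$ is
the least value of $\nu$ on $\mathfrak a$.

\section{A monad associated to a Pl\"ucker matrix}

{\bf 1.1. Definition.}\quad
(i) A \textit{Pl\"ucker matrix} is an alternating matrix $(p_{ij})$ such that
\[
p_{hi}p_{jl}-p_{hj}p_{il}+p_{hl}p_{ij}=0,\quad \forall h,i,j,l.
\]
We refer to this equality as \textit{the relation} $[h,i,j,l]$. A Pl\"ucker
matrix over $k[z_1,\dots ,z_d]$ is called \textit{primary} if the set of
common zeros of its entries is exactly the origin.

(ii) The rows $s_i$ of a primary Pl\"ucker matrix generate a rank $2$ vector
bundle $E$ on $U_d$. It carries a nondegenerate alternating form, denoted by
$\wedge$, such that $s_i\wedge s_j=p_{ij}$. Any three local sections of $E$
satisfy
\[
(s\wedge s')\,e=(e\wedge s')\,s+(s\wedge e)\,s'.
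\tag{1}
\]

(iii) If $(p_{ij})$ is a primary Pl\"ucker matrix then so is its
\textit{Frobenius pull-back} $(p_{ij}^{\,p})$.

\vskip3mm
{\bf 1.2. Theorem.}\quad
\textit{Consider a primary Pl\"ucker matrix of size} $2r+2$ \textit{over}
$S=k[z_1,\dots ,z_d]$, \textit{with rows} $a,b,e_1,\dots ,e_{2r}$, \textit{and
put} $\mu :=\sum_{i=1}^re_{2i-1}\wedge e_{2i}$. \textit{Assume that}:\\
\hspace*{3mm} (i) $a\wedge b$ \textit{belongs to the ideal of} $S$
\textit{generated by the elements} $e_i\wedge e_j$,\\
\hspace*{3mm} (ii) $\mu$ \textit{vanishes on a two-dimensional linear
subspace} $\Lambda$ \textit{of} ${\mathbb A}^d$.\\
\textit{Then there exists a vector bundle of rank} $2r$ \textit{on} $U_{d+1}$
\textit{which is non-free at the origin}.
\vskip3mm

\begin{proof}
Replace the matrix by its Frobenius pull-back. Condition (i) is preserved, and
we may now write $\mu =\gamma t^2$, where $\gamma ,t\in S$ and $t$ vanishes on
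$\Lambda$. Let $\tau$ be the last coordinate on ${\mathbb A}^{d+1}$, and let
$X:=U_d\times {\mathbb A}^1$ be the complement of the $\tau$-axis. We denote
the pull-back of $E$ to $X$ again by $E$.

\vskip2mm
{\it Step} 1: \textit{the complex}. Define endomorphisms $A$, $B$ of $E$ by
\[
A(e):=(a\wedge e)\,a,\qquad B(e):=(b\wedge e)\,b.
\]
One has $A^2=B^2=0$ and
\[
(AB-BA)(e)=(a\wedge b)\bigl((b\wedge e)\,a+(a\wedge e)\,b\bigr).
\]
Let $I:{\mathcal O}^{2r}\rightarrow E$ be the morphism defined by
$e_1,\dots ,e_{2r}$, and let $J_0:E\rightarrow {\mathcal O}^{2r}$ be the
morphism with components
\[
J_0(e)_{2i-1}:=e\wedge e_{2i},\qquad J_0(e)_{2i}:=e_{2i-1}\wedge e.
\]
By (1), $IJ_0=\mu\cdot \text{id}_E$. By (1) and condition (i), there are
$g,h\in S^{2r}$ such that $(a\wedge b)a=I(g)$ and $(a\wedge b)b=I(h)$. Put
\[
J_1(e):=(b\wedge e)\,g+(a\wedge e)\,h,\qquad J:=J_0-J_1.
\]
Then $IJ_1=AB-BA$, hence
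\[
AB-BA+IJ=\gamma t^2\cdot \text{id}_E.
\tag{2}
\]
Put $C:=B-\tau +\gamma (A+t)$ and consider, on $X$, the sequence
\[
E\overset{\alpha}{\longrightarrow}E\oplus E\oplus {\mathcal O}^{2r}
\overset{\beta}{\longrightarrow}E,\qquad
\alpha :=\begin{pmatrix}A-t\\ C\\ J\end{pmatrix},\quad
\beta :=(\tau -B,\ A-t,\ I).
\tag{3}
\]
By (2), $\beta \alpha =AB-BA+\gamma (A^2-t^2)+IJ=0$.

\vskip2mm
{\it Step} 2: (3) \textit{is a monad}. Fix a point of $X$. If $t\neq 0$ at
this point then $A-t$ is invertible, so $\alpha$ is injective and $\beta$ is
surjective. Assume that $t=0$.

If $\tau \neq 0$ then $\tau -B$ is invertible and $\beta$ is surjective. If
$\tau =0$ then the image of $\beta$ is
$\text{Im}\,A+\text{Im}\,B+\text{Im}\,I$. This space is spanned by
$a,b,e_1,\dots ,e_{2r}$, hence it is the whole fibre of $E$.

Let $e\neq 0$ be a vector with $\alpha (e)=0$. Then $A(e)=0$ and
$B(e)=\tau e$. Since $B$ is nilpotent, $B(e)=0$. The equality $A(e)=0$ implies
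$a\wedge e=0$, whether $a$ vanishes at the point or not. Likewise,
$b\wedge e=0$. It follows that $J_1(e)=0$, hence $J_0(e)=0$, that is,
$e\wedge e_i=0$ for all $i$. Thus $e$ is orthogonal to a system of generators
of the fibre, which is impossible.

The cohomology $F$ of (3) is consequently a vector bundle of rank $2r$ on $X$.

\vskip2mm
{\it Step} 3: \textit{extension to} $U_{d+1}$. The endomorphism $B+\gamma A$
has trace $0$ and determinant $\gamma (a\wedge b)^2$, hence
\[
\delta :=\det C=(\tau -\gamma t)^2+\gamma (a\wedge b)^2.
\]
This polynomial restricts to $\tau^2$ on the $\tau$-axis. Therefore the open
set $V:=\{\tau \delta \neq 0\}$ satisfies $V\cup X=U_{d+1}$. On $V\cap X$ the
first component of $\beta$ and the second component of $\alpha$ are
isomorphisms, so $F\simeq {\mathcal O}^{2r}$ there. Gluing $F$ with
${\mathcal O}_V^{2r}$ we get a vector bundle on $U_{d+1}$, still denoted by
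$F$.

\vskip2mm
{\it Step} 4: $F$ \textit{is non-free at the origin}. Let $O$ be the local
ring of $\Lambda \times {\mathbb A}^1$ at the origin, and $T$ its punctured
spectrum. The ring $O$ is regular of dimension $3$, hence
$\text{H}^0(T,{\mathcal O})=O$ and $\text{H}^1(T,{\mathcal O})=0$. It suffices
to prove that $\text{H}^1(T,F|_T)\neq 0$.

The restriction of $E$ to the punctured spectrum of the two-dimensional
regular ring ${\mathcal O}_{\Lambda ,0}$ is free. Choose a basis. Then
$a,b,e_i$ become vectors with two entries in ${\mathcal O}_{\Lambda ,0}$, and
the restriction of (3) to $T\cap X$ comes from a complex of free $O$-modules
\[
O^2\overset{\alpha}{\longrightarrow}O^{2r+4}
\overset{\beta}{\longrightarrow}O^2.
\]
This complex is a monad on the whole of $T$, because $\tau -B$ and $C$ are
invertible on $T\cap V$. Its cohomology agrees with $F|_T$ outside a subset of
codimension $2$, hence it is isomorphic to $F|_T$. The cohomology sequences
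of the monad now give an injection
\[
\text{Coker}(\beta :O^{2r+4}\rightarrow O^2)\hookrightarrow
\text{H}^1(T,F|_T).
\]
Modulo the maximal ideal of $O$, the image of $\beta$ lies in the span of the
vectors $a,b,e_1,\dots ,e_{2r}$. The determinants of pairs of these vectors
are, up to a unit, entries of the Pl\"ucker matrix, so they vanish at the
origin. The span has therefore dimension at most $1$, and the cokernel is not
zero.
\end{proof}

\vskip3mm
{\bf 1.3. Example.}\quad
Let $q\geq 3$ be a power of $p$ and put $\lambda :=u_1x_2-u_2x_1$. The
formulae
\[
p_{01}=x_1^q,\quad p_{02}=\lambda ,\quad p_{03}=x_2^q,\quad
p_{12}=u_1^q,\quad p_{13}=\lambda^{q-1},\quad p_{23}=-u_2^q
\]
define a primary Pl\"ucker matrix over $k[u_1,u_2,x_1,x_2]$. Theorem 1.2
applies with $(a,b,e_1,e_2)=(s_1,s_3,s_0,s_2)$ and gives a non-free rank $2$
bundle on $U_5$. The existence of such bundles is known from \cite{kum}. In
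the next three sections we find an analogue of this matrix having size $6$.

\section{A Pl\"ucker matrix of additive polynomials}

{\bf 2.1. Definition.}\quad
Fix a power $q\geq 7$ of $p$ and put
\[
K:=q^3,\qquad D:=q^2+q+1,\qquad N:=qD.
\]

(i) Let ${\widetilde R}:=k[u_1,u_2,v_1,v_2,w,x_1,x_2]$ and
\[
f:=w^{q+1}-u_1^qv_2+u_2^qv_1,\qquad R:={\widetilde R}/(f).
\]
The polynomial $f$ is irreducible, so $R$ is a domain of dimension $6$.

(ii) Put $\lambda :=u_1x_2-u_2x_1$, $t_i:=u_i^q\lambda -wx_i^q$ for $i=1,2$,
and
\begin{gather*}
r_1:=x_1^K,\qquad r_2:=u_1^{q^2}t_1+v_1x_1^{q^2},\qquad
r_3:=w^q\lambda +v_1x_2^q-v_2x_1^q,\\
r_4:=u_2^{q^2}t_2+v_2x_2^{q^2},\qquad r_5:=x_2^K.
\end{gather*}

(iii) Put $m_1:=u_1^qv_2$ and $m_2:=u_2^qv_1$, so that $m_1-m_2=w^{q+1}$ in
$R$, and
\begin{gather*}
c_2:=u_1^Kw^q+v_1r_2^{q-1},\qquad c_4:=u_2^Kw^q+v_2r_4^{q-1},\\
c_3:=wm_1^q+w^{q^2}m_2-v_1v_2r_3^{q-1}.
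\end{gather*}

The $r_i$ are additive polynomials in $x_1,x_2$. They cut out a family of
infinitesimal subgroup schemes of order $q^3$ of ${\mathbb G}_a^2$, and the
next lemma records a Euclidean algorithm for them, in the spirit of Ore
\cite{ore}. This is the origin of the formulae, but it will not be used in the
proofs.

\vskip3mm
{\bf 2.2. Lemma.}\quad
\textit{The following relations hold in} $R$:
\begin{align*}
v_1^{q+1}r_1-c_2r_2+u_1^Nr_3&=0,\tag{4}\\
v_2^{q+1}r_2-c_3r_3-v_1^{q+1}r_4&=0,\tag{5}\\
u_2^Nr_3-c_4r_4+v_2^{q+1}r_5&=0.\tag{6}
\end{align*}

\begin{proof}
From $\lambda^q=u_1^qx_2^q-u_2^qx_1^q$ and $f=0$ one gets
\[
u_i^q(v_1x_2^q-v_2x_1^q)=v_i\lambda^q-w^{q+1}x_i^q,\quad i=1,2,
\]
whence
\[
u_i^qr_3=w^qt_i+v_i\lambda^q,\quad i=1,2.
\tag{7}
\]
Since $t_1^q=u_1^{q^2}\lambda^q-w^qx_1^{q^2}$, multiplying (7) for $i=1$ by
$u_1^{q^2}$ gives
\[
u_1^{q^2+q}r_3=w^qr_2+v_1t_1^q.
\]
Multiply this by $u_1^K$ and use $u_1^Kt_1^q=r_2^q-v_1^qr_1$. The result is
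(4). The same computation for $i=2$ gives (6).

To prove (5), notice first that
\[
v_2^{q+1}r_2-v_1^{q+1}r_4=m_1^qv_2t_1-m_2^qv_1t_2
-v_1v_2(r_3^q-w^{q^2}\lambda^q).
\tag{8}
\]
By (7), $w^qv_2t_1=m_1r_3-v_1v_2\lambda^q$ and
$w^qv_1t_2=m_2r_3-v_1v_2\lambda^q$. Moreover,
\[
m_1^q-m_2^q=w^{q^2+q},\qquad m_1^{q+1}-m_2^{q+1}=w^q(wm_1^q+w^{q^2}m_2).
\]
As $R$ is a domain, we may cancel $w^q$ and obtain
\[
m_1^qv_2t_1-m_2^qv_1t_2=(wm_1^q+w^{q^2}m_2)r_3-v_1v_2w^{q^2}\lambda^q.
\]
Substituting this into (8) gives (5).
\end{proof}

\vskip3mm
{\bf 2.3. Proposition.}\quad
\textit{There exists a Pl\"ucker matrix} $(p_{ij})_{0\leq i,j\leq 5}$
\textit{over} $R$ \textit{with} $p_{0i}=r_i$ \textit{for} $1\leq i\leq 5$
\textit{and}
\begin{gather*}
p_{12}=u_1^N,\qquad p_{23}=v_1^{q+1},\qquad p_{34}=-v_2^{q+1},\qquad
p_{45}=-u_2^N,\\
p_{13}=c_2,\qquad p_{24}=-c_3,\qquad p_{35}=-c_4.
\end{gather*}
\textit{The entry} $p_{15}$ \textit{vanishes for} $x_1=x_2=0$, \textit{and it
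is a polynomial in} $c_2,c_3,c_4$ \textit{with coefficients in the fraction
field} $L$ \textit{of} $k[u_1,u_2,v_1,v_2,w]/(f)$.
\vskip3mm

\begin{proof}
Consider the following vectors with entries in the fraction field of $R$:
\[
s_0:=(1,0),\qquad s_1:=(0,r_1),\qquad s_2:=(-u_1^N/r_1,\ r_2).
\]
Define $s_3,s_4,s_5$ successively by the relations (4), (5), (6), written with
$s_i$ in place of $r_i$, and put $p_{ij}:=\det (s_i,s_j)$. This is a Pl\"ucker
matrix. By Lemma 2.2 the second coordinate of $s_i$ is $r_i$, hence
$p_{0i}=r_i$. Clearly $p_{12}=u_1^N$. Taking the determinant of the first
defining relation with $s_1$ and with $s_2$ gives $p_{13}$ and $p_{23}$. The
second relation gives $p_{24}$ and $p_{34}$ in the same way, and the third
gives $p_{35}$ and $p_{45}$.

It remains to show that $p_{14},p_{25},p_{15}\in R$. For $i=1,2$ the ring
$R/(v_i)$ is a domain in which $r_3\neq 0$, hence $v_i^{q+1},r_3$ is a regular
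sequence in $R$. Consequently, a fraction lies in $R$ as soon as its products
with $v_i^{q+1}$ and with $r_3$ lie in $R$. This applies
\begin{itemize}
\item to $p_{14}$, by the relations $[1,2,3,4]$ and $[0,1,3,4]$,
\item to $p_{25}$, by the relations $[2,3,4,5]$ and $[0,2,3,5]$,
\item then to $p_{15}$, by the relations $[1,2,3,5]$ and $[0,1,3,5]$.
\end{itemize}
The relations $[2,3,4,5]$ and $[1,2,3,5]$ also show that
$p_{15}\in L[c_2,c_3,c_4]$. Finally, $[0,1,3,5]$ reads
\[
r_3\,p_{15}=x_2^Kc_2-x_1^Kc_4.
\]
In $L[x_1,x_2]$ the polynomial $r_3$ has order $1$ at the origin, and the
right hand side has order at least $K$. Hence $p_{15}$ has no constant term.
\end{proof}

\vskip3mm
{\bf 2.4. Definition.} (The gradings)\\
\hspace*{3mm} (i) We grade ${\widetilde R}$ by the free abelian group with
basis $\xi_1,\xi_2,\theta$, as follows:
\begin{gather*}
\deg x_i=\xi_i,\qquad \deg u_1=\theta -\xi_2,\qquad \deg u_2=\theta -\xi_1,\\
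\deg w=\omega :=(q+1)\theta -q(\xi_1+\xi_2),\\
\deg v_1=q\omega +\theta -q\xi_2,\qquad \deg v_2=q\omega +\theta -q\xi_1.
\end{gather*}
One checks on the formulae that $f$, $\lambda$, the $t_i$, $r_i$, $c_i$ and
the relations (4)--(6) are homogeneous, with $\deg \lambda =\theta$ and
$\deg f=(q+1)\omega$. Define $n_0$ and $n_1,\dots ,n_5$ by
\[
2n_0:=\deg r_1+\deg r_2-N\deg u_1=K(\xi_1+\xi_2)-(K-1)\theta
\tag{9}
\]
and $n_i:=\deg r_i-n_0$. For $i\geq 1$ the first coordinate of the vector
$s_i$ from the preceding proof is homogeneous of degree $\deg r_i-2n_0$.
Hence $p_{ij}$ \textit{is homogeneous of degree} $n_i+n_j$.

(ii) The \textit{special grading} is obtained by putting $\xi_1=\xi_2=0$ and
$\theta =1$. The degrees of $x_i$, $u_i$, $w$, $v_i$ become $0$, $1$, $q+1$,
$D$, respectively, and
\[
-n_0=n_1=n_5=(q-1)D/2,\qquad n_2=n_3=n_4=(q+1)D/2.
\]
In particular, the special degree of each $p_{ij}$ is a multiple of $D$, and
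that of $p_{15}$ is $(q-1)D$.

\vskip3mm
{\bf 2.5. Lemma.}\quad
\textit{The set of common zeros of the} $p_{ij}$ \textit{in} $\text{Spec}\,R$
\textit{is the origin}.
\vskip3mm

\begin{proof}
At a common zero of $p_{01},p_{12},p_{23},p_{34},p_{45},p_{05}$ all the $x_i$,
$u_i$, $v_i$ vanish, and then so does $w$. Conversely, $p_{01}$ and $p_{05}$
vanish at the origin, and the other entries above the diagonal have positive
special degree.
\end{proof}

\section{An integral dependence relation}

In Example 1.3 the entry $p_{13}$ is the $(q-1)$st power of an entry of the
row $s_0$. For the matrix of Proposition 2.3 a similar statement holds up to
integral closure.

\vskip3mm
{\bf 3.1. Proposition.}\quad
\textit{Let} ${\mathfrak a}:=(r_1,\dots ,r_5)\subset R$. \textit{Then}
$p_{15}\in \overline{{\mathfrak a}^{q-1}}$.
\vskip3mm

\begin{proof}
By the valuative criterion (\cite{hus}, Section 6.8), it suffices to prove
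that $\nu (p_{15})\geq (q-1)\nu ({\mathfrak a})$ for every discrete valuation
$\nu$ of the fraction field of $R$ which is nonnegative on $R$. Let
$V\subseteq L$ be the valuation ring of the restriction of $\nu$ to $L$, and
$\kappa$ its residue field. We use the special grading.

Consider the elements $u_1^D$, $v_1$, $v_2$, $u_2^D$, numbered from $1$ to
$4$ in this order. They have degree $D$. Choose one of them, say the $j$th,
with least value, and call it $z$. The entry $p_{j,j+1}$ is, up to sign, a
power of $z$. We have $\nu (u_i)\geq \nu (z)/D$ and $\nu (v_i)\geq \nu (z)$.
The equation $f=0$ and the equality $q+D=(q+1)^2$ give
$\nu (w)\geq (q+1)\nu (z)/D$. Consequently:
\[
\textit{a homogeneous element of } R \textit{ of degree } mD
\textit{ lies in } z^mV[x_1,x_2].
\tag{10}
\]
Put $\rho_1:=r_1$, $\rho_5:=r_5$ and $\rho_i:=r_i/z$ for $i=2,3,4$. These are
polynomials in $V[x_1,x_2]$ without constant term. Put $g:=\rho_j$ and
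$h:=\rho_{j+1}$.

\vskip2mm
{\bf Assertion 1.}\quad \textit{The reductions of} $g$ \textit{and} $h$
\textit{in} $\kappa [x_1,x_2]$ \textit{are algebraically independent over}
$\kappa$.
\vskip2mm

The relation $[0,i,j,j+1]$ reads
\[
p_{j,j+1}\,r_i=p_{i,j+1}\,r_j-p_{ij}\,r_{j+1}.
\]
It is homogeneous. Dividing it by the power of $z$ of the same degree and
using (10), we see that $\rho_i\in (g,h)V[x_1,x_2]$ for every $i$. In
particular, $x_1^K$ and $x_2^K$ lie in this ideal. The reductions of $g$ and
$h$ therefore define a morphism
${\mathbb A}^2_{\kappa}\rightarrow {\mathbb A}^2_{\kappa}$ whose fibre over
the origin is a single point. Such a morphism is dominant.

\vskip2mm
{\bf Assertion 2.}\quad $p_{15}=z^{q-1}\Phi (g,h)$, \textit{where}
$\Phi \in L[G,H]$ \textit{involves only monomials of degree at least} $q-1$.
\vskip2mm

Each $c_i$ is of the form $c_i'+c_i''r_i^{q-1}$ with $c_i',c_i''\in L$. Hence
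each of the relations (4)--(6) expresses its first $r$, and also its last $r$,
as a polynomial over $L$ without constant term in the other two. Starting from
$r_j,r_{j+1}$ and working in both directions, we find that every $r_i$ lies in
the ideal ${\mathfrak n}:=(g,h)$ of the ring $L[g,h]$. It follows that
$c_i\in L+{\mathfrak n}^{q-1}$. By Proposition 2.3,
$p_{15}\in L+{\mathfrak n}^{q-1}$, and the component in $L$ is zero because
$p_{15}$ vanishes for $x_1=x_2=0$. This proves Assertion 2.

\vskip2mm
By (10), $\Phi (g,h)\in V[x_1,x_2]$. We claim that $\Phi \in V[G,H]$.
Otherwise, divide $\Phi$ by a coefficient of least value. The resulting
polynomial has coefficients in $V$, its reduction is nonzero, and this
reduction is an algebraic relation between the reductions of $g$ and $h$. This
contradicts Assertion 1.

Since $\nu (g)\geq 0$, $\nu (h)\geq 0$ and $zg,zh\in {\mathfrak a}$, we
conclude that
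\[
\nu (p_{15})\geq (q-1)\bigl(\nu (z)+\min \{\nu (g),\nu (h)\}\bigr)
\geq (q-1)\,\nu ({\mathfrak a}).\qedhere
\]
\end{proof}

\section{The bundles of rank four}

We now remove the equation $f=0$. The function $f$ will take the place of the
variable $x_1$, and the Frobenius morphism will make the resulting errors
divisible by a high power of $f$.

\vskip3mm
{\bf 4.1. Definition.}\quad
Let $S:=k[u_1,u_2,v_1,v_2,w,x_2]$, and let $Q>K$ be a power of $p$. Define a
homomorphism $\varphi :{\widetilde R}\rightarrow S$ by
\[
u_i\mapsto u_i^Q,\qquad v_i\mapsto v_i^Q,\qquad w\mapsto w^Q,\qquad
x_1\mapsto f,\qquad x_2\mapsto x_2.
\]
Notice that $\varphi (f)=f^Q$. Lift $(p_{ij})$ to an alternating matrix
$({\widetilde p}_{ij})$ over ${\widetilde R}$ with homogeneous entries, taking
${\widetilde p}_{0i}$ to be the polynomial $r_i$ of Definition 2.1. Put
\[
P_{ij}:=f^{-K}\,\varphi ({\widetilde p}_{0i}\,{\widetilde p}_{1j}-
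{\widetilde p}_{0j}\,{\widetilde p}_{1i}),\quad 0\leq i,j\leq 5.
\]

\vskip3mm
{\bf 4.2. Lemma.}\quad
$(P_{ij})$ \textit{is a primary Pl\"ucker matrix over} $S$. \textit{One has}
$P_{ij}\equiv \varphi ({\widetilde p}_{ij})$ \textit{modulo} $f^{Q-K}$,
\textit{with equality for} $i=0$ \textit{and for} $i=1$.
\vskip3mm

\begin{proof}
Up to a common factor, the $P_{ij}$ are the maximal minors of a $2\times 6$
matrix, so they satisfy the Pl\"ucker relations. By the relation $[0,1,i,j]$,
\[
{\widetilde p}_{0i}\,{\widetilde p}_{1j}-{\widetilde p}_{0j}\,
{\widetilde p}_{1i}\equiv x_1^K\,{\widetilde p}_{ij}\quad \text{modulo } f,
\]
with equality for $i=0$ and for $i=1$. Applying $\varphi$ and dividing by
$f^K$ we get $P_{ij}\in S$, together with the stated congruence.

Since $P_{01}=f^K$, the common zeros of the $P_{ij}$ lie on the hypersurface
$f=0$. On this hypersurface $(P_{ij})$ is the pull-back of $(p_{ij})$ by the
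morphism to $\text{Spec}\,R$ which is induced by $\varphi$. The inverse image
of the origin under this morphism is the origin, and Lemma 2.5 applies.
\end{proof}

\vskip3mm
We shall use the Brian\c{c}on--Skoda theorem in the form proved by Lipman and
Sathaye \cite{lis} (see also \cite{hus}, Chapter 13): \textit{if an ideal}
$\mathfrak b$ \textit{of a regular domain is generated by} $l$
\textit{elements then}
$\overline{{\mathfrak b}^{\,l}}\subseteq {\mathfrak b}$.

\vskip3mm
{\bf 4.3. Proposition.}\quad
\textit{If} $Q$ \textit{is large enough then} $P_{15}$ \textit{belongs to the
ideal} ${\mathfrak b}:=(P_{01},\dots ,P_{05})$ \textit{of} $S$.
\vskip3mm

\begin{proof}
By Proposition 3.1 there are an integer $n$ and elements
$a_i\in (r_1,\dots ,r_5)^{(q-1)i}$ of ${\widetilde R}$ such that
\[
{\widetilde p}_{15}^{\;n}+a_1{\widetilde p}_{15}^{\;n-1}+\dots +a_n\in (f).
\]
They do not depend on $Q$. Applying $\varphi$ we get
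\[
P_{15}^n+\varphi (a_1)P_{15}^{n-1}+\dots +\varphi (a_n)\in (f^Q),\qquad
\varphi (a_i)\in {\mathfrak b}^{(q-1)i}.
\]
Take $Q\geq K(q-1)n$. Since $f^K\in {\mathfrak b}$, we have
$f^Q\in {\mathfrak b}^{(q-1)n}$, and the error can be absorbed in the last
coefficient. Thus $P_{15}$ is integral over ${\mathfrak b}^{q-1}$. As
$q-1\geq 5$ and $\mathfrak b$ has five generators, the Brian\c{c}on--Skoda
theorem gives $P_{15}\in {\mathfrak b}$.
\end{proof}

\vskip3mm
{\bf 4.4. Theorem.}\quad
\textit{Let} $p$ \textit{be a prime}.\\
\hspace*{3mm} (a) \textit{There exists a vector bundle of rank} $4$
\textit{on} ${\mathbb A}^7_{{\mathbb F}_p}\setminus \{0\}$ \textit{which is
non-free at the origin}.\\
\hspace*{3mm} (b) \textit{The punctured spectrum of every Cohen--Macaulay
local ring of dimension} $7$ \textit{and characteristic} $p$ \textit{carries a
non-free vector bundle of rank} $4$.
\vskip3mm

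\begin{proof}
(a) Choose $Q$ as in Proposition 4.3 and write
$P_{15}=\sum_{j=1}^5\gamma_jP_{0j}$ with $\gamma_j\in S$. Let
$s_0,\dots ,s_5$ now denote the generating sections of the bundle defined by
$(P_{ij})$ on $U_6$. Put
\[
a:=s_1-\gamma_5s_0,\qquad b:=s_5+\gamma_1s_0,\qquad
(e_1,e_2,e_3,e_4):=(s_0,s_3,s_2,s_4).
\]
This is an invertible change of generators over $S$, so the Pl\"ucker matrix
of the new generators is again primary. We have
\[
a\wedge b=P_{15}-\gamma_1P_{01}-\gamma_5P_{05}
=\gamma_2P_{02}+\gamma_3P_{03}+\gamma_4P_{04},
\]
hence condition (i) of Theorem 1.2 is satisfied.

Let $\Lambda$ be the plane $u_1=u_2=w=x_2=0$. The polynomial $f$ vanishes on
$\Lambda$. Hence so do $\varphi (x_1)$, $\varphi (x_2)$, $\varphi (w)$, and
therefore $\varphi (r_3)$ and $\varphi (c_3)$. By Lemma 4.2,
\[
\mu =P_{03}+P_{24}\equiv \varphi (r_3-c_3)\quad \text{modulo } f,
\]
so condition (ii) is satisfied as well. Theorem 1.2, with $d=6$ and $r=2$,
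gives the required bundle $F$.

(b) Let $O$ be the local ring of ${\mathbb A}^7_{{\mathbb F}_p}$ at the
origin, and $M$ the module of sections of $F$ over its punctured spectrum. By
(a), the finitely generated module $M$ is not free. Let $O'$ be a ring as in
the statement. A system of parameters of $O'$ defines a local homomorphism
$O\rightarrow O'$, which is flat (\cite{mat}, Theorem 23.1). The inverse image
of the punctured spectrum of $O$ is the punctured spectrum of $O'$. By flat
base change, the module of sections of the pull-back $F'$ of $F$ is
$M\otimes_OO'$. If $F'$ were free then this module would be free, and so would
$M$, by faithful flatness.
\end{proof}

\vskip3mm
{\bf 4.5. Remarks.}\quad
(i) Line bundles on the punctured spectrum of a regular local ring are
trivial. Theorem 4.4 thus gives, over a regular local ring of dimension $7$
and characteristic $p$, an indecomposable bundle of rank $2$, $3$ or $4$. We
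have not determined whether $F$ itself is indecomposable.

(ii) In the monad (3), the morphisms $J_0$ and $J_1$ have the same degree only
if each of the summands of $\mu$ has twice the degree of $a\wedge b$. We know
no grading of $S$ with positive weights for which this holds. This is the
reason why Theorem 4.4 is a local statement and does not provide a bundle on
${\mathbb P}^6$.

\section{Rank two bundles on the projective space of dimension five}

Unlike the monad, the matrix $(P_{ij})$ is homogeneous for many positive
gradings. It therefore defines rank $2$ bundles on ${\mathbb P}^5$. Tango's
bundle \cite{ta2} arises from a Pl\"ucker matrix of size $6$ too, but only in
characteristic $2$.

\vskip3mm
{\bf 5.1. Theorem.}\quad
\textit{Over every field of positive characteristic there exist an
indecomposable vector bundle} $\mathcal E$ \textit{of rank} $2$ \textit{on}
${\mathbb P}^5$ \textit{and an integer} $m$ \textit{such that}
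\[
c_1({\mathcal E})=0,\qquad c_2({\mathcal E})=-m^2,\qquad
\text{H}^0({\mathcal E}(-1))\neq 0.
\]

\begin{proof}
Assign rational values to $\xi_1,\xi_2,\theta$ in Definition 2.4, subject to
the condition
\[
\xi_1=(q+1)\,\omega /Q.
\tag{11}
\]
Grade $S$ by giving $x_2$ the degree $\xi_2$, and each of the other variables
its degree in ${\widetilde R}$ divided by $Q$. By (11), $f\in S$ has degree
$\xi_1$. Hence $\varphi$ preserves degrees, and $P_{ij}$ is homogeneous of
degree $n_i+n_j$.

We normalize $\omega =1$, so that $\xi_1=(q+1)/Q$ and
$\theta =(1+q\xi_1+q\xi_2)/(q+1)$. When $\xi_1$ and $\xi_2$ tend to $0$, the
grading of ${\widetilde R}$ tends to a positive multiple of the special
grading. We can therefore fix $Q$ so large that, for all small
$\xi_2\geq 0$, the degrees of $u_i$, $v_i$, $w$ are positive and $n_0<0$.

By (9), $n_0$ is an affine function of $\xi_2$. The conic
\[
m^2=n_0(\xi_2)^2-K\xi_1\xi_2
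\]
has the nonsingular rational point $(\xi_2,m)=(0,n_0(0))$, at which $\xi_2$ is
a local parameter. Its rational points are dense among the real points near
this one. Choose such a rational point with $\xi_2>0$ small. Multiplying all
the degrees, and $m$, by a common positive integer, we may assume that $m$ and
the $n_i$ are integers and that the six variables $z_0,\dots ,z_5$ of $S$ have
positive integral degrees.

Let $k'$ be the given field. Substitute $z_i\mapsto X_i^{\deg z_i}$ in
$(P_{ij})$. This gives a homogeneous Pl\"ucker matrix over
$k'[X_0,\dots ,X_5]$ whose entries vanish simultaneously only at the origin.
It defines a morphism
\[
{\textstyle \bigoplus_i}\,{\mathcal O}_{{\mathbb P}^5}(-n_i)\longrightarrow
{\textstyle \bigoplus_j}\,{\mathcal O}_{{\mathbb P}^5}(n_j)
\]
of constant rank $2$. Let $\mathcal E$ be its image. It has trivial
determinant, and the rows of the matrix give sections
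$s_i\in \text{H}^0({\mathcal E}(n_i))$. Since $n_0<0$ and $s_0\neq 0$, we have
$\text{H}^0({\mathcal E}(-1))\neq 0$.

If $\mathcal E$ were a sum of two line bundles, the entries of the Pl\"ucker
matrix would be the maximal minors of a $2\times 6$ matrix of forms. A proper
ideal generated by such minors has height at most $5$ (Eagon and Northcott
\cite{ean}), while ours has height $6$. Thus $\mathcal E$ is indecomposable.

Finally, the zero scheme of $s_0$ is defined by the extension of the ideal
${\mathfrak b}=(P_{01},\dots ,P_{05})$. The radical of $\mathfrak b$ is the
prime ideal ${\mathfrak p}:=(f,x_2)$. In $S_{\mathfrak p}$ the elements $u_1$
and $P_{12}$ are units, so the relations $[0,1,2,i]$ show that
${\mathfrak b}S_{\mathfrak p}=(f^K,P_{02})$. Since
$P_{02}\equiv u_1^{QD}x_2$ modulo $f$, the elements $f,P_{02}$ form a regular
system of parameters of $S_{\mathfrak p}$. Hence
$S_{\mathfrak p}/{\mathfrak b}S_{\mathfrak p}$ has length $K$. The
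substitution being flat, the cycle of zeros of $s_0$ is $K$ times a complete
intersection of type $(\xi_1,\xi_2)$. It follows that
\[
c_2({\mathcal E})=c_2({\mathcal E}(n_0))-n_0^2=K\xi_1\xi_2-n_0^2=-m^2.
\qedhere
\]
\end{proof}

\begin{thebibliography}{30}
\bibitem{coa} I. Coand\u{a}, \textit{The Horrocks correspondence for coherent
              sheaves on projective spaces}, Homology, Homotopy Appl.
              \textbf{12}, No.1, 327-353 (2010).
\bibitem{don} S.K. Donaldson, \textit{Instantons and geometric invariant
              theory}, Comm. Math. Phys. \textbf{93}, 453-460 (1984).
\bibitem{ean} J.A. Eagon and D.G. Northcott, \textit{Ideals defined by
              matrices and a certain complex associated with them}, Proc.
              Roy. Soc. London Ser. A \textbf{269}, 188-204 (1962).
\bibitem{egr} E.G. Evans and P. Griffith, \textit{The syzygy problem}, Ann.
              Math. \textbf{114}, 323-333 (1981).
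\bibitem{grs} H. Grauert and M. Schneider, \textit{Komplexe Unterr\"aume und
              holomorphe Vektorraumb\"undel vom Rang zwei}, Math. Ann.
              \textbf{230}, 75-90 (1977).
\bibitem{ha1} R. Hartshorne, \textit{Varieties of small codimension in
              projective space}, Bull. Amer. Math. Soc. \textbf{80}, No.6,
              1017-1032 (1974).
\bibitem{ha2} R. Hartshorne, \textit{Algebraic vector bundles on projective
              spaces: a problem list}, Topology \textbf{18}, No.2, 117-128
              (1979).
\bibitem{ho1} G. Horrocks, \textit{Vector bundles on the punctured spectrum
              of a local ring}, Proc. London Math. Soc. \textbf{14}, 689-713
              (1964).
\bibitem{ho2} G. Horrocks, \textit{Examples of rank three vector bundles on
              five-dimensional projective space}, J. London Math. Soc.
              \textbf{18}, 15-27 (1978).
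\bibitem{hmu} G. Horrocks and D. Mumford, \textit{A rank} $2$ \textit{vector
              bundle on} ${\mathbb P}^4$ \textit{with} $15{,}000$
              \textit{symmetries}, Topology \textbf{12}, 63-81 (1973).
\bibitem{hus} C. Huneke and I. Swanson, \textit{Integral closure of ideals,
              rings, and modules}, London Math. Soc. Lecture Note Ser.
              \textbf{336}, (Cambridge Univ. Press, 2006).
\bibitem{kum} N. Mohan Kumar, \textit{Construction of rank two vector bundles
              on} ${\mathbb P}^4$ \textit{in positive characteristic},
              Invent. Math. \textbf{130}, 277-286 (1997).
\bibitem{kp1} N. Mohan Kumar, C. Peterson and A.P. Rao, \textit{Construction
              of low rank vector bundles on} ${\mathbb P}^4$ \textit{and}
              ${\mathbb P}^5$, J. Algebraic Geom. \textbf{11}, 203-217 (2002).
\bibitem{kp2} N. Mohan Kumar, C. Peterson and A.P. Rao, \textit{Monads on
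              projective spaces}, Manuscripta Math. \textbf{112}, 183-189
              (2003).
\bibitem{lis} J. Lipman and A. Sathaye, \textit{Jacobian ideals and a theorem
              of Brian\c{c}on--Skoda}, Michigan Math. J. \textbf{28},
              199-222 (1981).
\bibitem{mat} H. Matsumura, \textit{Commutative ring theory}, Cambridge
              Studies in Advanced Math. \textbf{8}, (Cambridge Univ. Press,
              1986).
\bibitem{ore} O. Ore, \textit{On a special class of polynomials}, Trans.
              Amer. Math. Soc. \textbf{35}, 559-584 (1933).
\bibitem{rar} Z. Ran and J. Rathmann, \textit{A family of indecomposable
              rank}-$n$ \textit{vector bundles on}
              ${\mathbb P}^n\times {\mathbb P}^n$ \textit{in positive
              characteristics}, \texttt{arXiv:2503.24339}.
\bibitem{ta1} H. Tango, \textit{An example of indecomposable vector bundle of
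              rank} $n-1$ \textit{on} ${\mathbb P}^n$, J. Math. Kyoto Univ.
              \textbf{16}, 137-141 (1976).
\bibitem{ta2} H. Tango, \textit{On morphisms from projective space}
              ${\mathbb P}^n$ \textit{to the Grassmann variety}
              $\text{Gr}(n,d)$, J. Math. Kyoto Univ. \textbf{16}, 201-207
              (1976).
\end{thebibliography}
\end{document}
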